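# Every isometric filling of the circle has area greater than 6.05

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that an orientable Riemannian surface which fills a circle of length $2\pi$ without shortcuts has area at least $2\pi=6.283\ldots$. We prove the lower bound $6.05$ for every compact filling, of any genus, orientable or not. The proof maps the filling onto the hemisphere by a barycentre construction, estimates the Jacobian with the Schwarz–Pick lemma, and reduces it with a quadratic correction.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with arc distance $|\alpha-\beta|$. A compact connected Riemannian surface $M$ *isometrically fills* $\mathbb T$ if $\partial M=\mathbb T$ and $d_M(\alpha,\beta)=|\alpha-\beta|$ for all boundary points.

Gromov [8] conjectured that an orientable isometric filling has area at least $2\pi$, the area of the hemisphere. This inequality is known for discs [8], for genus one [1], and for Möbius bands [7]. For unrestricted topology, the previous bounds known to me are the following.

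| Source | Lower bound | Fillings |
|---|---|---|
| Briggs–Wells [3] | $\sqrt3\pi^2/4\approx4.274$ | all |
| Züst [9] | $\pi^2/2\approx4.935$ | orientable |
| Chen–Li–Zhong [6] | $14\zeta(3)/\pi\approx5.357$ | all |
| Chen–Li–Zhong [6] | $5.40154$ | orientable |
| Züst [10] | $11\pi^2/20\approx5.428$ | all |

Züst obtains further bounds from finite linear programs. The introduction of [10] reports one exceeding $5.5$.

**Theorem 1.** *Let $M$ be a compact connected Riemannian surface, orientable or not. Suppose that $\gamma:\mathbb T\to\partial M$ is a homeomorphism with $d_M(\gamma(\alpha),\gamma(\beta))\ge|\alpha-\beta|$ for all $\alpha,\beta$. Then*
$$\operatorname{Area}(M)>6.05 .$$

This is more than $96\%$ of the conjectured value. The conjecture itself is not proved here.

By scaling, a filling of a circle of length $\ell$ with $d_M\ge\delta\,d_{\partial M}$ on the boundary has area greater than $0.153\,\delta^2\ell^2$. The corresponding bound in [3] is $\frac{\sqrt3}{16}\delta^3\ell^2\approx0.108\,\delta^3\ell^2$.

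**Method and credit.** As in [9, 10], we map $M$ into the injective hull $E$ of the circle, which contains the hemisphere. We then retract $E$ onto the hemisphere.

Projecting a function space onto a model, and perturbing the projection at second order to lower its Jacobian, is the strategy of Burago and Ivanov [4, 5] for almost flat and almost hyperbolic metrics. It is related to the barycentre method [2]. Bessel's inequality and the mod 2 degree are used as in [6].

The new ingredient is global control of the retraction. On each fibre, the two Fourier coefficients that govern the Jacobian are described by the Schwarz–Pick lemma (§3). This already gives area greater than $5.9$ (§4). An explicit correction (§5) gives $6.05$. The numerical steps are elementary inequalities that can be checked by hand.

## 2. Coordinates

Let
$$E=\{g:\mathbb T\to\mathbb R\ :\ g\text{ is 1-Lipschitz},\ g(\alpha+\pi)=-g(\alpha)\},$$
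with the supremum metric. Write points of the closed unit hemisphere $H$ as
$$x=(r\cos\varphi,\ r\sin\varphi,\ h),\qquad r=\sin\theta,\quad h=\cos\theta\ge0 .$$
Let $H^\circ=\{h>0\}$, and let $H^*$ be $H^\circ$ without the pole. Each $x\in H$ defines an element of $E$:
$$G_x(\alpha)=\arcsin\bigl(r\cos(\alpha-\varphi)\bigr).$$

For $x$ on the equator, $G_x(\alpha)=\pi/2-|\alpha-\varphi|$. We call these the *boundary functions*. Every $g\in E$ satisfies $g\le\pi/2$. If $g(\varphi)=\pi/2$, then $g$ is the boundary function at $\varphi$.

On $H^*$, identify tangent planes with $\mathbb C$ using the frame $(\partial_\theta,r^{-1}\partial_\varphi)$, and put
$$\zeta=d\theta+ir\,d\varphi,\qquad T=\frac rh,\qquad \varepsilon=\frac{1-h}{1+h},\qquad \omega=-\frac{1+h^2}{2h}\,d\varphi .$$
The gradient of $x\mapsto G_x(\alpha)$ is the unit vector
$$e^{is}=\frac{h\cos(\alpha-\varphi)+i\sin(\alpha-\varphi)}{\sqrt{1-r^2\cos^2(\alpha-\varphi)}} .$$
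For fixed $x$, the map $\alpha\mapsto s$ is a circle diffeomorphism commuting with translation by $\pi$. Differentiating $G$ and the relation $\tan s=\tan(\alpha-\varphi)/h$ gives
$$d_xG=\operatorname{Re}(e^{is}\bar\zeta),\qquad \partial_\alpha G=-r\sin s,\qquad d_xs=\omega+\tfrac T2\operatorname{Im}(e^{2is}\bar\zeta),\tag{1}$$
$$s_\alpha:=\partial_\alpha s=\frac{h}{1-r^2\cos^2(\alpha-\varphi)}=\frac{1-r^2\sin^2s}{h}=\frac{r^2}{4h}\bigl(\varepsilon+\varepsilon^{-1}+2\cos2s\bigr).\tag{2}$$

Write $\langle\,\cdot\,\rangle=\frac1{2\pi}\int_0^{2\pi}\cdot\;ds$. For a pair $(x,g)$ define
$$n=g-G_x,\qquad n_k=\langle ne^{-iks}\rangle,\qquad c_k=\tfrac12kTn_k,\qquad q=c_3 .$$
For $g\in E$, only odd $k$ occur. Call $(x,g)\in H^*\times E$ **balanced** if $n_1=0$.

Each $n_k$ is a smooth function on $H^*\times L^2(\mathbb T)$. Since $d_x(e^{-iks}s_\alpha)=\partial_\alpha(e^{-iks}d_xs)$, formula (1) gives
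$$dn_k=\langle(dg-d_xG)e^{-iks}\rangle-ik\omega n_k-\tfrac12c_{k-2}\bar\zeta+\tfrac12c_{k+2}\zeta .$$
Put $F_k=2\langle dg\;e^{-iks}\rangle$. At a balanced pair we obtain
$$\begin{aligned}
2\,dn_1&=F_1-\bar\zeta+q\zeta,\\
2(dn_3+3i\omega n_3)&=F_3+c_5\zeta,\\
2(dn_5+5i\omega n_5)&=F_5-q\bar\zeta+c_7\zeta .
\end{aligned}\tag{3}$$

## 3. Balanced pairs

Define
$$\rho(x)=\frac r\pi\Bigl(1-\frac{r^2}9\Bigr).$$
Then $0.2829\,r\le\rho\le r/\pi$ and $\rho\le 8/(9\pi)$. Since $h$ is uniformly distributed on $[0,1]$ with respect to area,
$$\frac1{2\pi}\int_H\rho^2=\frac1{\pi^2}\Bigl(\frac23-\frac{16}{135}+\frac{16}{2835}\Bigr)<0.05612 .\tag{4}$$

This section proves the following estimate.

**Proposition 2.** *For a balanced pair put $u=c_5-q/6$, $Q=|q|$ and $U=|u|$. Then*
$$Q\le1.034\,\rho,\qquad U^2+0.64\,Q^2\le1.115\,\rho^2,\qquad |c_7|\le1.35 .$$
*In particular, $Q,U\le0.3$ and $U^2+0.64\,Q^2\le0.09$.*

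### 3.1. The Schwarz–Pick step

Set
$$X=r^2,\qquad K=\frac4{\pi r},\qquad \Lambda=\frac{\sin(\pi h/2)}h,\qquad \Gamma=\frac{4\cos(\pi h/2)}{\pi X},$$
$$a=\frac{\Lambda-1}{\Lambda+1},\qquad m=\frac{2\Gamma}{\Lambda+1},\qquad b=\frac mK,\qquad \delta=1-m .$$

**Lemma 3.** *If $(x,g)$ is balanced, then $g$ is not a boundary function. Moreover, there are $w,w'\in\mathbb C$ with $|w'|\le1-|w|^2$ such that*
$$q=-\delta+Kaw,$$
$$u=C_0+Ka\Bigl[\bigl(C_1-\tfrac16\bigr)w-b(1-a)w^2+\tfrac13a^2w^3+w'\Bigr],$$
*where*
$$C_0=m\Bigl(\frac{b^2}3-a\Bigr)+\Bigl(\frac4X-\frac{11}6\Bigr)\delta,\qquad C_1=b^2-2a .$$

*Proof.* Regard $y=dg/d\alpha$ as a function of $s$, with Fourier coefficients $y_k$. Then $|y|\le1$ almost everywhere. Writing $n'=dn/ds$, we have
$$y+r\sin s=s_\alpha n',\qquad n'=\frac{2i}T\sum_kc_ke^{iks}.\tag{5}$$

Consider the odd holomorphic function $\Psi(z)=\frac{\pi}{2i}\sum_{k>0}y_kz^k$ on the unit disc. Since $c_{\pm1}=0$, comparing coefficients in (5) with the help of (2) gives
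$$K\Psi(z)-z=(z^{-2}+\varepsilon+\varepsilon^{-1}+z^2)\sum_{k\ge3}c_kz^k .\tag{6}$$

The Poisson integral of $y$ is $-\frac4\pi\operatorname{Im}\Psi$. Hence $|\operatorname{Im}\Psi|\le\pi/4$, and so $|\tanh\Psi|\le1$. By the Schwarz lemma,
$$\tanh\Psi(z)=zS(z^2),$$
where $S(z)=S_0+S_1z+\cdots$ is holomorphic and $|S|\le1$. The coefficients of $z$ and $z^3$ in (6) give
$$q=KS_0-1,\qquad c_5=K\bigl(S_1+\tfrac13S_0^3\bigr)-(\varepsilon+\varepsilon^{-1})q.\tag{7}$$

The right side of (6) vanishes at $z=i\sqrt\varepsilon$, and $r\sqrt\varepsilon=1-h$. Balancing therefore prescribes one value of $S$:
$$S(-\varepsilon)=\beta:=\frac{\tan(\pi(1-h)/4)}{\sqrt\varepsilon}.$$
We have $0<\beta<1$, because $\sqrt\varepsilon=\tan(\theta/2)$ and $1-\cos\theta<2\theta/\pi$.

For a boundary function, $y$ is a translate of $\operatorname{sgn}\sin s$. Then $|y_1|=2/\pi$ and $|S_0|=1$, so $S$ is a unimodular constant. This contradicts $\beta<1$ and proves the first assertion.

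We now perform one step of Schur's algorithm. By the Schwarz–Pick lemma,
$$\frac{S(z)-\beta}{1-\beta S(z)}=\frac{z+\varepsilon}{1+\varepsilon z}\,(\sigma_0+\sigma_1z+\cdots),\qquad|\sigma_1|\le1-|\sigma_0|^2 .$$
Put
$$\eta=\beta\varepsilon,\qquad w=\frac{\sigma_0+\eta}{1+\eta\sigma_0},\qquad w'=\frac{(1-\eta^2)\sigma_1}{(1+\eta\sigma_0)^2}.$$
Then $|w'|\le1-|w|^2$. The half-angle formula $\beta^2\varepsilon=(1-h\Lambda)/(1+h\Lambda)$ gives
$$a=\frac{\varepsilon(1-\beta^2)}{1-\eta^2},\qquad b=\frac{\beta(1-\varepsilon^2)}{1-\eta^2},$$
and hence $b(\eta+\eta^{-1})=\varepsilon+\varepsilon^{-1}-2a$. Solving for $S_0$ and $S_1$, we find
$$S_0=\frac{\beta+\varepsilon\sigma_0}{1+\eta\sigma_0}=b+aw,$$
$$S_1=\frac{(1-\beta^2)\bigl((1-\varepsilon^2)\sigma_0+\varepsilon\sigma_1\bigr)}{(1+\eta\sigma_0)^2}=ab\bigl((\eta+\eta^{-1})w-1-w^2\bigr)+aw' .$$
Substitute these in (7) and use $\varepsilon+\varepsilon^{-1}=4/X-2$. ∎

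### 3.2. Estimates for the coefficients

**Lemma 4.** *For $0<X<1$:*

1. $0\le Ka\le\rho$ *and* $0\le\delta\le0.034\rho$;
2. $|C_0|\le0.01\rho$;
3. $0\le C_1\le\frac16$ *and* $\bigl(\frac16-C_1\bigr)+b(1-a)+\frac13a^2\le0.644$.

*Proof.* Write
$$f(X)=X\Gamma=\frac4\pi\cos\Bigl(\frac\pi2\sqrt{1-X}\Bigr)=\sum_{j\ge1}e_jX^j .$$
Then $\Lambda=f'$ and $4(1-X)f''-2f'+\frac{\pi^2}4f=0$. Thus
$$4(j+1)(j+2)e_{j+2}=2(j+1)(2j+1)e_{j+1}-\tfrac{\pi^2}4e_j,$$
$$e_1=1,\qquad e_2=\tfrac14,\qquad e_3=\frac{12-\pi^2}{96},\qquad e_4=\frac{10-\pi^2}{128}.$$
All $e_j$ are positive, because
$$e_j=\frac\pi2\,\frac{(\pi^2/16)^{j-1}}{j!\,(j-1)!}\int_0^1(1-t^2)^{j-1}\cos\frac{\pi t}2\,dt .$$
Indeed, this formula holds for $j=1,2$, and two integrations by parts show that its right side satisfies the recurrence.

It follows that
$$1+\Lambda=2+\tfrac12X+X^2E_1,\qquad 1+\Lambda-2\Gamma=X^2E_2,$$
where $E_1=3e_3+4e_4X+\cdots$ and $E_2=e_3+2e_4X+\cdots$ are convex on $[0,1]$. Their values at $1$ are $\frac\pi2-\frac32$ and $1+\frac\pi2-\frac8\pi$. Comparing each with its tangent at $0$ and its chord gives
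$$0.0665+0.004X\le E_1\le0.0666+0.0043X,$$
$$0.0221+0.002X\le E_2\le0.0222+0.00213X .$$

*Part 1.* For a constant $\nu$, the difference $\frac X4(1-\nu X)-a$ has the sign of
$$\tfrac12-2\nu-\tfrac12\nu X-E_1(4-X+\nu X^2).$$
For $\nu=1/9$ this is at least $0.0113-0.0062X-0.0031X^2-0.0005X^3>0$. For $\nu=0.117$ it is at most $-0.008X$. Hence
$$\tfrac X4(1-0.117X)\le a\le\tfrac X4\bigl(1-\tfrac X9\bigr).\tag{8}$$
In particular $0\le Ka\le\rho$ and $a\le2/9$.

Next, $\delta/X^2=E_2/(1+\Lambda)$. Multiplying out gives
$$(0.011-0.0017X)(1+\Lambda)\le0.022+0.0021X\le E_2,$$
$$(0.0111-0.0016X)(1+\Lambda)\ge0.0222+0.00218X\ge E_2 .$$
Therefore
$$0.011-0.0017X\le\delta/X^2\le0.0111-0.0016X.\tag{9}$$
So $0.0093X^2\le\delta\le0.0095X\le0.034\rho$.

*Part 2.* Since $b^2=\pi^2Xm^2/16$ and $m=1-\delta$,
$$\frac{C_0}X=\frac{\pi^2}{48}-\frac aX+\Bigl(4-\frac{11X}6\Bigr)\frac{\delta}{X^2}-\delta\Bigl[\frac{\pi^2}{48}(1+m+m^2)-\frac aX\Bigr].$$
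The square bracket lies in $[0.36,0.40]$. By (8) and (9),
$$-0.0004+0.0008X-0.0014X^2\le C_0/X\le0.00002+0.0025X .$$
Thus $|C_0|\le0.0026X\le0.01\rho$.

*Part 3.* Using $1-2\delta\le m^2\le1-1.9\,\delta$, together with (8) and the bounds on $\delta$, we get
$$0.1168X+0.0438X^2\le C_1\le0.1169X+0.0585X^2-0.0109X^3<\tfrac16 .$$
The left side is at least $0.16\,r^3$. Since $b\le\pi r/4$, it follows that $C_1\ge0.33\,b^3$ and $C_1(1-b/2)\ge0.2\,b^3$. Substituting $ab=b(b^2-C_1)/2$, the quantity to be bounded becomes
$$\tfrac16+b-\tfrac12b^3-C_1\bigl(1-\tfrac b2\bigr)+\tfrac13a^2\ \le\ \tfrac16+(b-0.7b^3)+\tfrac4{243}.$$
Finally, $b-0.7b^3\le2/(3\sqrt{2.1})<0.4601$, so the total is less than $0.644$. ∎

### 3.3. Proof of Proposition 2

Put $t=|w|\in[0,1]$. Lemmas 3 and 4 give $Q\le(t+0.034)\rho$, which proves the first inequality.

Let $l=\frac16-C_1$ and $k=b(1-a)+\frac13a^2$. By Lemma 4(3),
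$$lt+kt^2=l(t-t^2)+(l+k)t^2\le\tfrac16(t-t^2)+0.644\,t^2 .$$
Together with $|w'|\le1-t^2$, this gives
$$U\le\bigl(1.01+\tfrac t6-0.522\,t^2\bigr)\rho .$$
Squaring and adding,
$$\begin{aligned}
\frac{U^2+0.64Q^2}{\rho^2}&\le1.021+0.381t-0.386t^2-0.174t^3+0.273t^4\\
&=1.114-0.01575t+0.01675t^2-(1-t)\bigl(t-\tfrac12\bigr)^2(0.372+0.273t)\\
&\le1.115 .
\end{aligned}$$
Since $\rho\le8/(9\pi)$, we get $Q,U\le0.3$ and $U^2+0.64Q^2\le0.09$. In particular $|c_5|\le0.35$.

By (2) and (5), the inequality $y^2\le1$ is equivalent to $s_\alpha n'^2-2rn'\sin s\le h$. Averaging and using $n_1=0$ gives $\langle s_\alpha n'^2\rangle\le h$. Since $s_\alpha=\frac{r^2}{4h\varepsilon}|1+\varepsilon e^{2is}|^2$, Parseval's identity turns this into
$$\sum_k|c_k+\varepsilon c_{k-2}|^2\le\varepsilon .$$
Hence $|c_7|\le1+|c_5|\le1.35$. ∎

## 4. The retraction

For $x\in H^\circ$ define
$$V_g(x)=\frac1\pi\int_{\mathbb T}\bigl(g(\alpha)-G_x(\alpha)\bigr)\,\nabla_xG_x(\alpha)\,\frac{h\,d\alpha}{1-r^2\cos^2(\alpha-\varphi)} .$$
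This vector field is jointly smooth in $(x,g)\in H^\circ\times L^2(\mathbb T)$, including at the pole. On $H^*$ it equals $2\bar n_1$.

**Proposition 5.** *If $g\in E$ is not a boundary function, then $V_g$ has exactly one zero $\Pi(g)$ in $H^\circ$. Setting $\Pi(G_x)=x$ for $x$ on the equator gives a continuous map $\Pi:E\to H$. Near each non-boundary function, $\Pi$ is the restriction of a smooth map defined on an open subset of $L^2(\mathbb T)$.*

*Proof.* At a zero in $H^*$, (3) shows that the derivative of $V_g$ is $\zeta\mapsto-\zeta+\bar q\bar\zeta$. Its determinant is $1-Q^2>0$ by Proposition 2. Near the pole, in the coordinates $(x_1,x_2)$,
$$V_g(x)=V_g(\text{pole})-(x_1,x_2)+O(r^2).$$
Thus every zero in $H^\circ$ is nondegenerate and has index $+1$.

As $h\to0$, we have $\alpha(s)-\varphi\to0$ for $|s|<\pi/2$. Elements of $E$ are 1-Lipschitz and antiperiodic, so $2\langle g\cos s\rangle-\frac4\pi g(\varphi)\to0$ uniformly in $g\in E$ and $\varphi$. Applying this to both $g$ and $G_x$, we find that the outward component of $V_g$ satisfies
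$$\operatorname{Re}V_g(x)=\tfrac4\pi\bigl(g(\varphi)-\tfrac\pi2\bigr)+o(1),\tag{10}$$
uniformly in $g$ and $\varphi$.

If $g$ is not a boundary function, then $\max g<\pi/2$. So $V_g$ points inward along every parallel sufficiently close to the equator. By the Poincaré–Hopf theorem it has exactly one zero. Local smoothness follows from the implicit function theorem and uniqueness.

A boundary function has no zero in $H^*$, by Lemma 3. It has none at the pole, since its first Fourier coefficient is nonzero.

For continuity, suppose that $g_j\to g$ and $\Pi(g_j)\to x$. If $x\in H^\circ$, then $V_g(x)=0$, so $g$ is not a boundary function and $x=\Pi(g)$. If $x$ is on the equator, then (10) and the definition of $\Pi$ on boundary functions give $g(\varphi)=\pi/2$. Again $x=\Pi(g)$. Since $H$ is compact, $\Pi$ is continuous. ∎

Now let $M$ be as in Theorem 1. For $p\in M$ put
$$f_\alpha(p)=\min_{\beta\in\mathbb T}\bigl(d_M(p,\gamma(\beta))+|\alpha-\beta|\bigr),\qquad g_p(\alpha)=\tfrac12\bigl(f_{\alpha+\pi}(p)-f_\alpha(p)\bigr).$$
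The map $p\mapsto g_p$ is 1-Lipschitz from $M$ to $E$. The hypothesis gives $f_\alpha(\gamma(\varphi))=|\alpha-\varphi|$, so $g_{\gamma(\varphi)}$ is the boundary function at $\varphi$.

Set $x(p)=\Pi(g_p)$ and $M^*=x^{-1}(H^*)$. The map $x$ is continuous on $M$, is locally Lipschitz on the open set $M^*$, and sends $\partial M$ homeomorphically onto the equator.

Any continuous map $M\to H$ with these boundary values is **surjective**. Otherwise, projecting from an omitted point would give a retraction of $M$ onto $\partial M$. This is impossible because $[\partial M]=0$ in $H_1(M;\mathbb Z/2)$.

By Rademacher's theorem for Hilbert-valued maps, $p\mapsto g_p\in L^2$ is differentiable almost everywhere. At a point of differentiability, the covector $dg(\alpha)$ has norm at most $1$ for almost every $\alpha$, as one sees from difference quotients in a countable dense set of directions. Bessel's inequality in the variable $s$ therefore gives
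$$|F_1|^2+|F_3|^2+|F_5|^2\le2\qquad\text{a.e. on }M^*,\tag{11}$$
where $|F|^2=|\operatorname{Re}F|^2+|\operatorname{Im}F|^2$. So the linear map $(F_1,F_3,F_5):T_pM\to\mathbb C^3$ does not increase area.

Since $n_1\equiv0$ along $M^*$, (3) gives
$$F_1=\bar\zeta-q\zeta.\tag{12}$$
Writing $J$ for the absolute Jacobian, we conclude that $(1-Q^2)\,Jx\le1$. The area formula, Proposition 2 and (4) already give
$$\operatorname{Area}(M)\ge\int_H\bigl(1-1.034^2\rho^2\bigr)>5.9 .$$

## 5. The correction

The loss in the last estimate is $Q^2$. The third equation of (3) shows that the divergence of $Tn_3\bar n_5$ contains a negative multiple of $Q^2$, and we use this to recover part of the loss.

On $M^*$ define the tangent vector
$$W=\frac T4\bigl(5n_3\bar n_5-|n_3|^2\bigr)=\frac qT\Bigl(\frac{\bar u}3-\frac{\bar q}{18}\Bigr)\in T_{x(p)}H,$$
and put $W=0$ outside $M^*$. Since $QU/3+Q^2/18\le0.26\,(U^2+0.64Q^2)$, Proposition 2 gives
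$$|W|\le0.0294\,hr\le0.0147.\tag{13}$$

Regard $x$ and $W$ as vectors in $\mathbb R^3$ and set
$$\Phi=\frac{x+W}{|x+W|}.$$
By (13), $\Phi$ is a continuous map from $M$ to $H$. It equals $x$ outside $M^*$ and is locally Lipschitz on $M^*$.

**Proposition 6.** *Almost everywhere on $M^*$, we have $J\Phi\le1+0.66\,\rho(x)^2$.*

*Proof.* **Step 1: the derivative.** In our frame the covariant derivative is $\nabla=d+ih\,d\varphi$. We have
$$\frac{dT}T+2i\omega+ih\,d\varphi=\frac{\bar\zeta}{rh},\qquad dT+ihT\,d\varphi=\zeta+\frac{T^2}2(\zeta+\bar\zeta).$$
Together with (3), these identities give
$$\nabla(Tn_3\bar n_5)=\frac{\bar c_5}5(F_3+c_5\zeta)+\frac q3(\bar F_5-\bar q\zeta+\bar c_7\bar\zeta)+\frac{4q\bar c_5}{15r^2}\bar\zeta,$$
$$\nabla(T|n_3|^2)=\frac{\bar q}3(F_3+c_5\zeta)+\frac q3(\bar F_3+\bar c_5\bar\zeta)+|n_3|^2\zeta+\frac{2Q^2}9(\zeta+\bar\zeta).$$
Therefore
$$\zeta+\nabla W=\lambda\zeta+\mu\bar\zeta+\Bigl(\frac{\bar u}4-\frac{\bar q}{24}\Bigr)F_3-\frac q{12}\bar F_3+\frac{5q}{12}\bar F_5,\tag{14}$$
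where
$$\lambda=1+\frac{U^2}4-\frac{23Q^2}{48}-\frac{|n_3|^2}4-\frac i{12}\operatorname{Im}(\bar qu),$$
$$\mu=\frac{5q\bar c_7}{12}+\frac{q\bar c_5}{3r^2}-\frac{q\bar c_5}{12}-\frac{Q^2}{18}.$$

By Proposition 2, $|n_3|=2Q/(3T)\le0.22$, so $\operatorname{Re}\lambda\ge0.94$. Using $Q,U\le0.3$,
$$|\lambda|^2\le\Bigl(1+\frac{U^2}4-\frac{23Q^2}{48}\Bigr)^2+\frac{Q^2U^2}{144}\le1+0.506\,U^2-0.937\,Q^2.\tag{15}$$
In particular $|\lambda|\le1.023$. Since $|c_5|\le U+Q/6\le1.23\rho$ and $\rho\le r/\pi$, we also have
$$|\mu|\le0.169+0.043+0.009+0.005=0.226 .$$

**Step 2: normalisation.** In $\mathbb R^3$,
$$d(x+W)=dx+\nabla W-(W\cdot dx)\,x .$$
The signed Jacobian of $\Phi$ is the determinant of $x+W$ and its two partial derivatives, divided by $|x+W|^3$. Adding $(W\cdot dx)(x+W)$ to the derivative columns makes them tangent to $H$ at $x$. Hence $J\Phi$ is the absolute Jacobian of
$$\Xi=(1+|W|^2)^{-3/4}\Bigl(\zeta+\nabla W+\tfrac12|W|^2\zeta+\tfrac12W^2\bar\zeta\Bigr):T_pM\to\mathbb C .$$

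Substitute (14), and let $\lambda'$ and $\mu'$ be the resulting coefficients of $\zeta$ and $\bar\zeta$. Since $(1+|W|^2)^{3/4}\ge1+0.6|W|^2$ and $|\lambda|\ge0.94$, we have $|\lambda'|\le|\lambda|$. Also $|\mu'|\le0.23$. By (12),
$$\lambda'\zeta+\mu'\bar\zeta=A_1\bar F_1+B_1F_1,\qquad B_1=\frac{\mu'+\bar q\lambda'}{1-Q^2},\qquad A_1=\lambda'+qB_1 .$$

Thus $\Xi=\sum_{j=1,3,5}(A_j\bar F_j+B_jF_j)$. With $v=|B_1|$, the coefficients satisfy
$$v\le0.59,\qquad |A_1|\le|\lambda|+Qv\le1.2,$$
$$|A_3|\le\frac Q{12},\qquad |B_3|\le\frac U4+\frac Q{24},\qquad |A_5|\le\frac{5Q}{12},\qquad B_5=0 .$$
Put $\kappa=|A_3|^2+|B_3|^2+|A_5|^2$ and $\tau=|A_3B_3|$. Then
$$\kappa\le0.073\,U^2+0.193\,Q^2\le0.024,\qquad \tau\le0.0073\,Q.\tag{16}$$

**Step 3: the Jacobian.** The real-linear map $\mathbb C^3\to\mathbb C$ given by $z\mapsto\sum(A_j\bar z_j+B_jz_j)$ has squared singular values
$$\sum\bigl(|A_j|^2+|B_j|^2\bigr)\pm2\Bigl|\sum A_jB_j\Bigr| .$$
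Let $\mathcal J$ be the product of the two singular values. By (11), $J\Phi\le\mathcal J$, so we may assume $\mathcal J>1$.

From $|\sum A_jB_j|^2\ge|A_1|^2v^2-2\tau|A_1|v$ we obtain $\mathcal J^2\le Y^2+Z$, where
$$Y=|A_1|^2-v^2+\kappa,\qquad Z=4\kappa v^2+8\tau|A_1|v\le0.046 .$$
Since $Y^2>0.954$ and $Y\ge-v^2>-0.35$, we have $Y>0.976$. Consequently
$$\begin{aligned}
\mathcal J\le Y+\frac Z{1.976}&\le|\lambda|^2+\kappa+2(|\lambda|+0.018)Qv-(1-Q^2-2.03\kappa)v^2\\
&\le|\lambda|^2+\kappa+\frac{(|\lambda|+0.018)^2}{1-Q^2-2.03\kappa}\,Q^2 ,
\end{aligned}$$
where the last step maximises over $v$.

By (15) and (16), the fraction is at most
$$\frac{1.038+0.506\,U^2-0.937\,Q^2}{1-0.149\,U^2-1.392\,Q^2}\le1.12 .$$
After clearing the denominator, this last inequality follows from
$$0.673\,(U^2+0.64Q^2)+0.192\,Q^2\le0.865\cdot0.09<0.082 .$$

Combining this with (15), (16) and Proposition 2,
$$\mathcal J\le1+0.579\,U^2+0.376\,Q^2\le1+0.59\,(U^2+0.64Q^2)\le1+0.66\,\rho^2 .\qquad∎$$

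## 6. Proof of Theorem 1

The function $\rho^2=X(1-X/9)^2/\pi^2$ is $\pi^{-2}$-Lipschitz in $X$, and $X=\sin^2\theta$ is 1-Lipschitz on $H$. By (13), the distance from $x(p)$ to $\Phi(p)$ is at most $0.0147$. Since $0.66\cdot0.0147/\pi^2<0.001$, Proposition 6 gives
$$J\Phi\le\Omega\circ\Phi\quad\text{a.e. on }M^*,\qquad\text{where }\ \Omega=1.001+0.66\,\rho^2 .$$

The map $\Phi$ has the same boundary values as $x$, so it is surjective. It sends $M\setminus M^*$ into the union of the equator and the pole. Hence $\Phi(M^*)\supset H^*$. The area formula, the Cauchy–Schwarz inequality and (4) now give
$$\operatorname{Area}(M)\ge\int_{M^*}\frac{J\Phi}{\Omega\circ\Phi}\ge\int_H\frac1\Omega\ge\frac{(2\pi)^2}{\int_H\Omega}\ge\frac{2\pi}{1.001+0.66\cdot0.05612}>6.05 .\qquad∎$$
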